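\documentclass[11pt]{amsart}
\usepackage{fullpage}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{enumitem}
\usepackage[colorlinks=true,citecolor=blue,linkcolor=red]{hyperref}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\eps}{\varepsilon}
\newcommand{\Tree}{\mathcal T}
\newcommand{\Tr}{\operatorname{Tr}}
\newcommand{\poly}{\operatorname{poly}}
\newcommand{\E}{\mathbb E}

\begin{document}

\title{An $n^{2-o(1)}$ lower bound for counting spanning trees under SETH}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We prove conditional lower bounds for counting the spanning trees of a graph. Under the Strong Exponential Time Hypothesis (SETH), a $(1\pm1/\poly(n))$-approximation needs $n^{2-o(1)}$ time, even in simple unweighted graphs of maximum degree three. This is tight. It shows that the polynomial dependence on $1/\eps$ in the subquadratic algorithms, such as the $\widetilde O(m+n^{3/2}\eps^{-1})$ algorithm of Li and Yang, cannot be avoided. The key step stores a truth assignment in half its length along a cycle. This step also proves that SETH implies the $k$-Cycle Hypothesis, which has been used as a separate assumption. For approximation within a factor of two, we obtain $m^{9/8-o(1)}$ lower bounds for deterministic algorithms and for low-degree randomized algorithms from known hypotheses on Max-3-SAT, and for all randomized algorithms from a new one.
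\end{abstract}

\section{Introduction}

Let $G=(V,E,w)$ be a connected undirected graph with $n$ vertices, $m$ edges and positive weights. We ask how fast one can approximate
\[
 \Tree(G)=\sum_{T}\prod_{e\in T}w_e ,
\]
where $T$ ranges over the spanning trees. By Kirchhoff's theorem this is a determinant of the Laplacian with one row and column removed. Two neighboring tasks, solving a Laplacian system \cite{ST} and sampling a spanning tree \cite{ALOVV}, take nearly linear time with only polylogarithmic dependence on the error. Counting has been slower. For a $(1\pm\eps)$-approximation, Durfee, Peebles, Peng and Rao \cite{DPPR} achieved $\widetilde O(n^2\eps^{-2})$ time.\footnote{Factors polylogarithmic in the input size and in $1/\eps$ are suppressed by $\widetilde O$.} This was followed by $m^{1+o(1)}+n^{15/8+o(1)}\eps^{-7/4}$ \cite{CGPSSW}, by $\widetilde O(m^{3/2}\eps^{-1})$ \cite{LPY}, and by the $\widetilde O(m+n^{3/2}\eps^{-1})$ algorithm of Li and Yang \cite{LY}, who ask whether their bound is optimal.

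Much less is known about lower bounds. Musco, Netrapalli, Sidford, Ubaru and Woodruff \cite{MNSUW} reduced triangle detection to computing a determinant to high accuracy, and there is a related reduction for effective resistances \cite{DKS}. Triangles can be found in $O(m^{3/2})$ time, so these reductions cannot give a quadratic bound for sparse graphs. We know of no earlier superlinear lower bound for constant $\eps$.

\subsection{Main result}

SETH \cite{IP} states that for every $\delta>0$ there is a $k$ such that no randomized algorithm solves $k$-SAT on $N$ variables in $O(2^{(1-\delta)N})$ time. It determines the complexity of counting to high accuracy in sparse graphs.

\begin{theorem}\label{thm:main}
Assume SETH. For every $\delta>0$ there is a constant $C$ such that no randomized $O(n^{2-\delta})$-time algorithm returns, with probability $2/3$, a $(1\pm n^{-C})$-approximation of $\Tree(G)$ for every connected simple unweighted graph $G$ with $n$ vertices and maximum degree three.
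\end{theorem}

The exponent $2$ is optimal. The determinant is a product of $n-1$ pivots, and each pivot can be found by one linear solve, which gives $\widetilde O(mn)$ time for every $\eps$. Theorem~\ref{thm:main} excludes subquadratic exact counting, and it excludes any running time of the form $n^{2-\delta}\eps^{-o(1)}$. Thus, under SETH, counting is polynomially harder than both solving and sampling.

The proof passes through a cycle detection problem. We describe its two halves next, and then turn to constant accuracy.

\subsection{Storing an assignment in half its length}

\begin{definition}
For $\ell\ge3$, an \emph{$\ell$-layered digraph} has disjoint vertex classes $V_0,\dots,V_{\ell-1}$ and edge classes $E_j\subseteq V_j\times V_{j+1}$, with indices modulo $\ell$. An \emph{$\ell$-cycle} is a directed cycle of length $\ell$.
\end{definition}

\begin{definition}
A \emph{$(k,B)$-system} has $B$ variables over a finite domain and, for each set of $k$ variables, a table of allowed joint values. A \emph{solution} is an assignment allowed by every table.
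\end{definition}

\begin{theorem}\label{thm:cycles}
Fix $2\le k\le B$ and put $\ell=\binom Bk+B$. Given a $(k,B)$-system over a domain of size $Q^2$, one can construct in $O(Q^{B+k+2})$ time an $\ell$-layered digraph whose $\ell$-cycles are in bijection with the solutions.
\end{theorem}

There are $Q^{2B}$ assignments, so for large $B$ the size of the graph is close to the square root of the search space. The idea is to represent a value $(a,d)$ by the arithmetic progression $a,a+d,a+2d,\dots$. A vertex remembers only one term. An edge sees two consecutive terms, and therefore sees the whole value. A single counter checks that the differences never change.

\begin{corollary}\label{cor:kcycle}
Assume SETH. For every $\delta>0$ there is an $\ell$ such that no randomized $O(m^{2-\delta})$-time algorithm decides whether an $\ell$-layered digraph with $m$ edges has an $\ell$-cycle.
\end{corollary}

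This conclusion gives the $k$-Cycle Hypothesis \cite{AHRVW}. To our knowledge it was not known to follow from SETH. Lincoln, Vassilevska Williams and Williams \cite{LVW} obtained the exponent $3/2$ from the hardness of Max-3-SAT, and obtained the exponent $2$ for weighted cycles or for combinatorial algorithms. Lower bounds that rest on the $k$-Cycle Hypothesis now hold under SETH. Examples are those for approximating the directed girth \cite{DV} and for incremental shortest paths \cite{PVW}.

\subsection{Detecting cycles by counting trees}

The second half compares two double covers of one graph. They differ only in whether going once around the layers exchanges the two sheets.

\begin{theorem}\label{thm:trees}
Given an $\ell$-layered digraph $H$ with $m\ge2$ edges, one can construct in $m\cdot\poly(\ell,\log m)$ time a number $\eta\ge m^{-O(\ell^2)}$ and two connected simple unweighted graphs $G^+,G^-$ of maximum degree three. Both have $n$ vertices, where $m\le n=O(\ell m\log m)$, and
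\[
 \log\frac{\Tree(G^-)}{\Tree(G^+)}\quad
 \begin{cases}\ \ge4\eta&\text{if $H$ has an $\ell$-cycle},\\
 \ \le\eta&\text{otherwise}.\end{cases}
\]
\end{theorem}

\subsection{Constant accuracy}

One cycle changes $\log\Tree(G)$ very little, so a factor-two approximation cannot see it. We give two ways around this obstacle. A deterministic algorithm can be used to check a guessed codeword, in which a single error forces many errors. An algebraic algorithm can be differentiated, which spreads its error over all the edges. The second method applies to the following class.

\begin{definition}\label{def:lowdeg}
A \emph{low-degree estimator} is a randomized algorithm that reads $G=(V,E,w)$ and outputs an arithmetic circuit $C$ in variables $(y_e)_{e\in E}$. The circuit uses $+$, $\times$ and real constants, and computes a polynomial of degree $m^{o(1)}$. For each fixed $y\in[1/2,3/2]^E$ it satisfies
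\[
 \E\bigl(C(y)-\log\Tree(G_y)\bigr)^2\le1,
\]
where $G_y$ has the weights $w_ey_e$.
\end{definition}

Such an algorithm may inspect the graph and the rough weights freely. Only the precise weights must be handled by arithmetic. Stochastic trace estimation with a polynomial approximation of the logarithm works in this way, and fast matrix multiplication is allowed.

Max-$k$-SAT asks whether some assignment satisfies at least $\sigma$ clauses of a $k$-CNF formula $\mathcal F$ with $N$ variables and $\poly(N)$ clauses. Write $Z(\mathcal F,\sigma)$ for the number of assignments that satisfy exactly $\sigma$ clauses.

\begin{theorem}\label{thm:constant}
Let $k\ge3$ and $0<c<1/(2k+2)$. There is a $\delta>0$ such that the following hold, where the input graphs have polynomially bounded weights.
\begin{enumerate}[label=(\alph*)]
\item If a deterministic algorithm approximates $\Tree(G)$ within a factor of two in $O(m^{1+c})$ time, then Max-$k$-SAT has a co-nondeterministic $O(2^{(1-\delta)N})$-time algorithm.
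\item If a low-degree estimator runs in $O(m^{1+c})$ time, then Max-$k$-SAT has a randomized algorithm that uses $O(2^{(1-\delta)N})$ arithmetic operations.
\item If a randomized algorithm approximates $\Tree(G)$ within a factor of two in $O(m^{1+c})$ time, then $Z(\mathcal F,\sigma)$ can be estimated to additive error $2^{N/2}$ in randomized $O(2^{(1-\delta)N})$ time.
\end{enumerate}
\end{theorem}

For $k=3$ the threshold is $m^{9/8}$. The conclusion of (b) contradicts the Max-3-SAT hypothesis of \cite{LVW}, taken in the arithmetic model. The conclusion of (a) contradicts its co-nondeterministic form, which is used in \cite{CKMS}. To exclude almost-linear time, hardness for any one value of $k$ is enough.

\subsection{Limits and sources of the ideas}

We do not settle whether $n^{3/2}$ is optimal at constant accuracy. Part (c) covers all randomized algorithms, but it needs a new hypothesis: that error $2^{N/2}$ requires $2^{N-o(N)}$ time, which is what both random sampling and exhaustive search take. We cannot derive this from a standard hypothesis. Also, the algorithm of \cite{LY} is not a low-degree estimator as written, because its sampling probabilities depend on the precise weights.

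The encoding in Theorem~\ref{thm:cycles} is a combinatorial relative of the degeneration of iterated matrix multiplication to a diagonal tensor, due to Strassen \cite{Str} for three matrices and to Vrana and Christandl \cite{VC} in general. Forcing equality by convexity goes back to Behrend \cite{Beh}, and Behrend's sets were used in SETH reductions in \cite{ABHS}. Reading a cycle count from a determinant follows \cite{MNSUW}, and the splitting of a double cover is standard \cite{BL}. The graph in Section~\ref{sec:sums} is a version of the hyperclique reduction of \cite{LVW}. Guessing a low-degree extension follows Williams \cite{Wil}.

\section{Preliminaries}

We write $[Q]=\{0,\dots,Q-1\}$. Logarithms are natural unless a base is shown. The error probability of a randomized approximation is reduced by taking medians. If a real matrix $Y$ has spectral radius below one, then
\begin{equation}\label{eq:series}
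 \log\det(I-Y)=-\sum_{j\ge1}\frac{\Tr Y^j}{j}.
\end{equation}

Consider a closed walk in the undirected graph underlying an $\ell$-layered digraph. Call it \emph{odd} if it uses edges of $E_{\ell-1}$ an odd number of times.

\begin{lemma}\label{lem:odd}
Every odd closed walk has length at least $\ell$. Those of length $\ell$ are exactly the $\ell$-cycles, each traversed from $\ell$ starting points in two directions.
\end{lemma}

\begin{proof}
For a closed walk, the number of forward steps in $E_j$ minus the number of backward steps in $E_j$ is the same for all $j$. For an odd walk this number is odd, so every class is used. If the length is $\ell$, each class is used once, always in the same direction.
\end{proof}

Next we realize signed edges by positive weights. Let $G_0$ be a connected weighted graph on $V\sqcup U$, with $U\ne\varnothing$, whose edges inside $V$ have weight one. Give each edge $e$ inside $V$ a label $x_e\in[-1,1]$. The \emph{lift} $G(x)$ has the vertices of $U$ and two copies $v^+,v^-$ of each $v\in V$. Its edges are as follows.
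\begin{itemize}
\item Edges inside $U$ are kept.
\item An edge $uv$ with $u\in U$ and $v\in V$ becomes $uv^+$ and $uv^-$, each with the old weight.
\item An edge $e=uv$ inside $V$ becomes $u^+v^+$ and $u^-v^-$ with weight $(1+x_e)/2$, and $u^+v^-$ and $u^-v^+$ with weight $(1-x_e)/2$.
\end{itemize}
Edges of weight zero are omitted. Let $D$ be the diagonal matrix of the weighted degrees in $G_0$ of the vertices of $V$. Let $A(x)$ be the symmetric matrix on $V$ with entry $x_e$ at each edge $e$ and zero elsewhere.

\begin{lemma}\label{lem:lift}
The graph $G(x)$ is connected, and $\Tree(G(x))=\kappa\det(D-A(x))$ for some $\kappa>0$ that does not depend on $x$.
\end{lemma}

The proof is in Section~\ref{sec:missing}. We also use three classical facts.

\begin{lemma}[Baur--Strassen \cite{BS}]\label{lem:bs}
If a polynomial has an arithmetic circuit of size $s$, then all its first partial derivatives at a point can be computed with $O(s)$ arithmetic operations.
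\end{lemma}

\begin{lemma}[Bernstein's inequality]\label{lem:bernstein}
A real polynomial $f$ of degree at most $\Delta$ satisfies $|f'(0)|\le2\Delta\max_{|z|\le1/2}|f(z)|$.
\end{lemma}

\begin{lemma}[Zeros of polynomials]\label{lem:zeros}
A nonzero polynomial of total degree $\Delta$ over $\mathbb F_p$ vanishes on at most a $\Delta/p$ fraction of the points. A nonzero real multilinear polynomial of degree $\Delta$ is nonzero on at least a $2^{-\Delta}$ fraction of the sign vectors.
\end{lemma}

\section{Constructing the layered digraph}

We derive Corollary~\ref{cor:kcycle} from Theorem~\ref{thm:cycles}, and then give the construction.

\begin{proof}[Proof of Corollary~\ref{cor:kcycle}]
Suppose that for some $0<\delta<1$ and every $\ell$ there is an $O(m^{2-\delta})$-time algorithm. Take a $k$-CNF formula with $k\ge2$, and put $B=\lceil4(k+2)/\delta\rceil$. Add dummy variables so that $2B$ divides $N$, and split the variables into $B$ equal blocks. Each block has $Q^2$ assignments, where $Q=2^{N/(2B)}$.

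Every clause meets at most $k$ blocks. The formula is therefore a $(k,B)$-system, whose tables can be computed in $Q^{2k}\poly(N)$ time. Theorem~\ref{thm:cycles} gives a layered digraph with
\[
 m=O(Q^{B+k+2})=O\bigl(2^{(1/2+\delta/8)N}\bigr).
\]
Hence $k$-SAT is solved in $O(2^{(1-\delta/4)N})$ time for every $k$, which contradicts SETH.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:cycles}]
Identify the domain with $[Q]^2$ and the variables with $1,\dots,B$. List the $k$-sets of variables as $S_0,\dots,S_{p-1}$, where $p=\binom Bk$. Every variable lies in $r=\binom{B-1}{k-1}$ of them. Let $h_{ij}$ be the number of sets among $S_0,\dots,S_{j-1}$ that contain $i$.

\textbf{Vertices.} Each of the $\ell=p+B$ layers consists of the pairs $(y,c)$ with
\[
 y\in[(r+1)Q]^B,\qquad c\in\{0,\dots,BrQ^2\},
\]
except that in $V_0$ we require $c=0$. An edge described below is present only if its head is a vertex of the next layer.

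\textbf{Reading edges.} Let $0\le j<p$ and $(y,c)\in V_j$. Choose $d_i\in[Q]$ for each $i\in S_j$, and put $a_i=y_i-h_{ij}d_i$. Suppose that every $a_i$ lies in $[Q]$ and that the table of $S_j$ allows the values $(a_i,d_i)_{i\in S_j}$. Then there is an edge that makes the update
\[
 y_i\leftarrow y_i+d_i\quad(i\in S_j),\qquad c\leftarrow c+\sum_{i\in S_j}d_i^2 .
\]

\textbf{Closing edges.} Let $1\le i\le B$ and $(y,c)\in V_{p+i-1}$. For each $\bar d_i\in[Q]$ there is an edge that makes the update
\[
 y_i\leftarrow y_i-r\bar d_i,\qquad c\leftarrow c-r\bar d_i^{\,2}.
\]

In both cases the choices can be recovered from the endpoints of the edge. There are $O(Q^{B+2})$ vertices, each of out-degree at most $Q^k$. This gives the time bound.

\textbf{From a solution to a cycle.} Given a solution $(a_i,d_i)_{i\le B}$, start at $(a,0)\in V_0$. Use the difference $d_i$ whenever variable $i$ is read or closed. In layer $j<p$ we have $y_i=a_i+h_{ij}d_i$, so the reading edge recovers $a_i$, and the table allows it. All coordinates stay in range. In layer $p$ we have $y=a+rd$ and $c=r\sum_id_i^2$, so the closing edges lead back to $(a,0)$.

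\textbf{From a cycle to a solution.} Take an $\ell$-cycle, and let $(y^0,0)$ be its vertex in $V_0$. Let $d_{i,1},\dots,d_{i,r}$ be the differences it uses when reading variable $i$, and let $\bar d_i$ be the one it uses when closing $i$. The cycle returns to its starting vertex, so
\[
 \sum_{h=1}^rd_{i,h}=r\bar d_i\quad\text{for every }i,
 \qquad
 \sum_{i=1}^B\sum_{h=1}^rd_{i,h}^2=r\sum_{i=1}^B\bar d_i^{\,2}.
\]
These identities give
\[
 \sum_{i,h}(d_{i,h}-\bar d_i)^2
 =\sum_{i,h}d_{i,h}^2-r\sum_i\bar d_i^{\,2}=0 .
\]
Thus $d_{i,h}=\bar d_i$ for all $i$ and $h$. In layer $j<p$ we then have $y_i=y_i^0+h_{ij}\bar d_i$. So every reading of variable $i$ sees the same value $(y^0_i,\bar d_i)$. These values pass all the tables and form a solution. The two maps are inverse to each other.
\end{proof}

\begin{remark}\label{rem:weaker}
Other hypotheses can replace SETH. Finding a $B$-clique in a $3$-uniform hypergraph on $Q^2$ vertices is a $(3,B)$-system. So Corollary~\ref{cor:kcycle}, and with it Theorem~\ref{thm:main}, also follows from the hyperclique hypothesis of \cite{LVW}.

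The construction also handles a branching program of size $s$. Read the blocks one at a time, in $r=s$ full rounds. During these rounds store the current node of the program in the vertex, starting from the initial node. Advance it whenever its variable lies in the block being read, and require acceptance at the end. Then $\ell=(s+1)B$, and the graph has size $Q^{B+3}s^{O(B)}$. By Theorem~\ref{thm:trees}, counting in $n^{2-\delta}\log^{O(1)}(1/\eps)$ time would solve satisfiability for branching programs of size $2^{o(N)}$ in $2^{(1-\Omega(\delta))N}$ time. This would refute the weaker hypothesis of \cite{AHVW}.
\end{remark}

\section{From cycles to spanning trees}

We first complete the proof of the main theorem, assuming Theorem~\ref{thm:trees}.

\begin{proof}[Proof of Theorem~\ref{thm:main}]
We may assume $\delta\le1$. Let $\ell$ be given by Corollary~\ref{cor:kcycle} for $\delta/2$. Choose $C=O(\ell^2)$ so that $m^{-C}\le\eta/4$ in Theorem~\ref{thm:trees}. Since $n\ge m$, a $(1\pm n^{-C})$-approximation determines each of $\log\Tree(G^\pm)$ to within $\eta/2$. The estimated difference is then at least $3\eta$ if $H$ has an $\ell$-cycle, and at most $2\eta$ otherwise. An $O(n^{2-\delta})$-time algorithm would thus detect $\ell$-cycles in $O(m^{2-\delta/2})$ time, a contradiction.
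\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:trees}]
Delete the isolated vertices of $H$, and put $t=\lceil11\ell\log_2m\rceil$.

\textbf{The graphs.} Replace each vertex $v$ of $H$ by a balanced binary tree $T_v$ with one leaf for each edge at $v$. Call these leaves \emph{ports}. Replace each edge of $H$ by a path with $t$ interior vertices that joins its two ports. Let $V$ be the set of all these vertices. Attach a pendant vertex to each interior vertex of each path, and let $U$ be the set of pendant vertices. Every component contains at least two of them, so we can connect the components by a matching inside $U$. Call the result $G_0$.

Let $x^+$ be the labeling that is $1$ everywhere. Let $x^-$ be $-1$ on the first edge of each path that replaces an edge of $E_{\ell-1}$, and $1$ elsewhere. Put $G^\pm=G(x^\pm)$. These graphs are simple and unweighted, have maximum degree three, and have $\Theta(mt)$ vertices. By Lemma~\ref{lem:lift} they are connected, and
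\[
 \frac{\Tree(G^-)}{\Tree(G^+)}=\frac{\det(D-A(x^-))}{\det(D-A(x^+))}.
\]

\textbf{Eliminating the paths.} In both matrices, the interior of a path contributes the $t\times t$ tridiagonal block $J_t$ with diagonal entries $3$ and adjacent entries $-1$. From $\det J_t=3\det J_{t-1}-\det J_{t-2}$ we get $2\le\det J_t/\det J_{t-1}\le3$. By Cramer's rule,
\[
 \theta:=(J_t^{-1})_{1t}=\frac1{\det J_t}\in[3^{-t},2^{-t}],
 \qquad
 \beta:=1-(J_t^{-1})_{11}=1-\frac{\det J_{t-1}}{\det J_t}\in[\tfrac12,1].
\]
After all these blocks are eliminated, the Schur complement is $M_0-\theta A^\pm$. Here $M_0$ is the direct sum of the Laplacians of the trees $T_v$, with $\beta$ added to the diagonal at every port. The matrix $A^+$ is the adjacency matrix of the matching that pairs the two ports of each edge. The matrix $A^-$ is the same, with the sign reversed on $E_{\ell-1}$.

The matrix $M_0$ is positive definite. Let $\Gamma$ be the restriction of $M_0^{-1}$ to the $2m$ ports, and regard $A^\pm$ as matrices on the ports. Then
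\[
 \det(M_0-\theta A^\pm)=\det M_0\cdot\det(I-\theta\Gamma A^\pm).
\]
We need two properties of $\Gamma$. First, let $f$ be supported on the ports and put $y=M_0^{-1}f$. Then
\[
 \tfrac12\|\Gamma f\|^2\le y^TM_0y=f^Ty\le\|f\|\,\|\Gamma f\|,
\]
so $\|\Gamma\|\le2$. Second, $\Gamma_{ab}=0$ for ports in different trees, while for ports in the same tree
\[
 \Gamma_{ab}\ge3^{-2\lceil\log_2m\rceil-1}\ge m^{-9}.
\]
Indeed, $M_0^{-1}$ is a sum over walks with nonnegative weights, and the diagonal entries of $M_0$ are at most $3$. The bound keeps only the shortest path from $a$ to $b$.

\textbf{Comparing the determinants.} By \eqref{eq:series},
\[
 \log\frac{\Tree(G^-)}{\Tree(G^+)}=\sum_{j\ge1}\frac{\theta^j}{j}\,c_j,
 \qquad c_j=\Tr(\Gamma A^+)^j-\Tr(\Gamma A^-)^j .
\]
Each trace is a sum over the closed walks of length $j$ in the undirected graph underlying $H$. The weight of a walk is a product of $j$ entries of $\Gamma$, and in the second trace the odd walks have sign $-1$. So $c_j$ is twice the total weight of the odd walks. In particular $c_j\ge0$, and the norm bound gives $c_j\le4m2^j$.

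Put $\eta=\theta^\ell m^{-9\ell}$, which is at least $m^{-O(\ell^2)}$. If $H$ has an $\ell$-cycle, Lemma~\ref{lem:odd} gives $c_\ell\ge4\ell m^{-9\ell}$, and the sum is at least $4\eta$. Otherwise $c_j=0$ for all $j\le\ell$. Since $\theta\le m^{-11\ell}$ and $\ell\ge3$, the sum is then at most
\[
 \sum_{j>\ell}\frac{4m}j(2\theta)^j\le2m(2\theta)^{\ell+1}
 \le m^{\ell+3}m^{-11\ell}\theta^\ell\le\eta .\qedhere
\]
\end{proof}

\section{From constant-factor counting to sums over assignments}\label{sec:sums}

This section develops the tool used in all three parts of Theorem~\ref{thm:constant}, and proves part (c).

\begin{definition}
Let $X=X_0\times X_1\times\dots\times X_g$, where $g\ge3$ is a constant and $|X_1|=\dots=|X_g|=Q$. A \emph{$(g,Q)$-sum} is an expression
\[
 \Sigma=\sum_{\alpha\in X}\prod_{j=1}^g\phi_j(\alpha),
\]
where $\phi_j:X\to[-1,1]$ does not depend on $\alpha_j$. Each $\phi_j$ is given by a table of $M=|X|/Q$ rational numbers with $O(\log M)$ bits. We call $M$ the \emph{size} of the sum.
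\end{definition}

\begin{lemma}\label{lem:maxsat}
Let $I_1,\dots,I_{k+1}$ be disjoint sets of $\log_2Q$ variables of a $k$-CNF formula $\mathcal F$. Let $X_j$ be the set of assignments to $I_j$, and $X_0$ the set of assignments to the remaining variables. Then $Z(\mathcal F,\sigma)$ is the total of $\poly(N)$ many $(k+1,Q)$-sums with $0/1$ tables. The tables can be computed in $M\poly(N)$ time.
\end{lemma}

\begin{proof}
Every clause avoids some $I_j$. Assign it to one such $j$. For each way of writing $\sigma=\sigma_1+\dots+\sigma_{k+1}$, let $\phi_j$ indicate that exactly $\sigma_j$ of the clauses assigned to $j$ are satisfied.
\end{proof}

We associate with $X$ a digraph $H_X$ with $\ell=2g$ layers. For $1\le j\le g$, the layer $V_{2j-2}$ consists of the tuples of $X$ with coordinate $j$ erased. The layer $V_{2j-1}$ consists of the tuples with coordinates $j$ and $j+1$ erased, where $g+1$ means $1$. Each vertex of an even layer is joined to its erasures in the two adjacent layers, and the edges point forward. Thus each edge class has $M$ edges. The degrees are $2$ in the even layers and $2Q$ in the odd layers.

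Along an $\ell$-cycle, each coordinate $j\ge1$ is erased on one interval of layers and is constant on the complementary interval. Hence the $\ell$-cycles correspond to the points of $X$. Label the edge leaving $\alpha\in V_{2j-2}$ by $\phi_j(\alpha)$, and label all other edges by $1$. At these labels, the polynomial
\[
 P(x)=\sum_{\ell\text{-cycles }K}\ \prod_{e\in K}x_e
\]
equals $\Sigma$.

Let $G_0$ be the undirected graph underlying $H_X$, together with one further vertex that forms the set $U$. Join this vertex to each $v$ by an edge of weight $\deg v$. Then $D_{vv}=2\deg v$, and the product of the $D_{vv}$ along any $\ell$-cycle is $\Lambda=(16Q)^g$. Put $F(x)=\log\Tree(G(x))$. The absolute row sums of $D^{-1}A(x)$ are at most $1/2$. So Lemma~\ref{lem:lift} and \eqref{eq:series} give
\begin{equation}\label{eq:F}
 F(x)=F(0)-\sum_{j\ge1}\frac1j\Tr\bigl(D^{-1}A(x)\bigr)^j,
 \qquad \bigl|\Tr(D^{-1}A(x))^j\bigr|\le\ell M2^{-j}.
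\end{equation}

\begin{lemma}\label{lem:estimate}
Fix $g\ge3$ and $\gamma>0$. A $(g,Q)$-sum of size $M$ can be estimated deterministically to additive error $O(Q^gM^\gamma)$ from factor-two approximations of $\Tree$ on $O(1)$ graphs. These graphs have $O(M)$ edges and polynomially bounded weights, and the additional time is $\widetilde O(M)$.
\end{lemma}

\begin{proof}
Let $x$ be the labeling above, and let $x^-$ be $x$ with the signs reversed on $E_{\ell-1}$. Write
\[
 f(z)=F(zx^-)-F(zx)=\sum_jf_jz^j .
\]
Only odd closed walks contribute. By \eqref{eq:F} and Lemma~\ref{lem:odd}, we have $f_\ell=4\Sigma/\Lambda$ and $|f_j|\le2\ell M2^{-j}$.

Put $q=\ell+\lceil\ell/\gamma\rceil$. Since Vandermonde matrices are invertible, there are rational constants $\lambda_0,\dots,\lambda_q$ such that, for $0\le j\le q$, the sum $\sum_i\lambda_ii^j$ is $1$ if $j=\ell$ and $0$ otherwise. Let $h=\Theta(M^{-\gamma/\ell})$ be a power of two with $qh\le1/2$. Then
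\[
 h^{-\ell}\sum_{i=0}^q\lambda_if(ih)=f_\ell+O(Mh^{q+1-\ell})=f_\ell+O(1).
\]
Two factor-two approximations give each $f(ih)$ to within $O(1)$. The graphs involved have weights between $1/4$ and $2Q$. We obtain $f_\ell$ to within $O(h^{-\ell})=O(M^\gamma)$, and we multiply by $\Lambda/4$.
\end{proof}

Since $c<1/(2k+2)$, we can fix a number $a$ with
\begin{equation}\label{eq:a}
 \frac c{1+c}<a<\frac1{2k+3}.
\end{equation}
The left inequality says that $(1-a)(1+c)<1$.

\begin{proof}[Proof of Theorem~\ref{thm:constant}(c)]
Apply Lemma~\ref{lem:maxsat} with $Q=2^{\lfloor aN\rfloor}$, so that $M=\Theta(2^{(1-a)N})$. Estimate each sum by Lemma~\ref{lem:estimate}, repeating every call $O(N)$ times and taking the median. The total time is $2^{(1-a)(1+c)N}\poly(N)$. The total error is at most $2^{(a(k+1)+\gamma)N}\poly(N)$. Since $a(k+1)<1/2$, this is below $2^{N/2}$ for small $\gamma$ and large $N$.
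\end{proof}

\section{Recovering exact answers from noisy sums}

\subsection{Deterministic algorithms}

We guess a table of partial sums, encoded so that a wrong table is wrong in half of its entries. Lemma~\ref{lem:estimate} is accurate enough to detect this.

\begin{proof}[Proof of Theorem~\ref{thm:constant}(a)]
Choose a constant $b\ge2$ so large that
\[
 d:=(2k+2)b+2k+4\qquad\text{satisfies}\qquad cd<b .
\]
After adding dummy variables, write an assignment as $d+b$ digits in base $h=2^{N/(d+b)}$. Call the last $b$ digits $v$, and call the other $d$ digits $u$. Split $u$ into a part $u_0$ with $2k+4$ digits and parts $u_1,\dots,u_{k+1}$ with $2b$ digits each. By Lemma~\ref{lem:maxsat}, it suffices to compute nondeterministically a sum
\[
 \Sigma=\sum_{u\in[h]^d}\ \sum_{v\in[h]^b}\ \prod_{j=1}^{k+1}\phi_j(u,v),
\]
where $\phi_j$ takes the values $0,1$ and does not depend on $u_j$. This means that some branch must accept, and that every accepting branch must output $\Sigma$.

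By Bertrand's postulate there are $d+b+1$ distinct primes between $2(k+1)dh$ and $O(h)$. Their product exceeds $2^N$. So it suffices to compute $\Sigma$ modulo each such prime $p$.

\textbf{The encoding.} For $v\in[h]^b$, extend $\phi_j(\cdot,v)$ to the polynomial $\widehat\phi_j(\cdot,v)$ on $\mathbb F_p^d$ that has degree below $h$ in each digit. It still does not depend on $u_j$. Regard its values as integers in $[p]$, and put $\widehat\phi_j=0$ for the other $v\in[p]^b$. Interpolating one digit at a time computes these tables in $\widetilde O(p^d)$ time. Define the integers
\[
 \Phi(u)=\sum_{v\in[p]^b}\prod_{j=1}^{k+1}\widehat\phi_j(u,v)\in[0,p^{b+k+1}],
 \qquad u\in[p]^d .
\]
Modulo $p$, the function $\Phi$ is a polynomial of total degree below $(k+1)dh\le p/2$. Also $\Sigma\equiv\sum_{u\in[h]^d}\Phi(u)\pmod p$.

\textbf{The test.} Guess an integer $y(u)\in[0,p^{b+k+1}]$ for every $u\in[p]^d$. Interpolate $y$ modulo $p$ in $\widetilde O(p^{d+1})$ time, and reject unless its total degree is below $p/2$. Next estimate
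\[
 W=\sum_u(\Phi(u)-y(u))^2=\sum_u\Phi(u)^2-2\sum_uy(u)\Phi(u)+\sum_uy(u)^2 .
\]
The last term is computed exactly. For the other two we use Lemma~\ref{lem:estimate} with $\gamma=1/d$.

The first term is a sum over triples $(u,v,v')$. Take $X_j$ to be the range of $u_j$ for $1\le j\le k+1$, put $u_0,v,v'$ into $X_0$, and use the factors $\widehat\phi_j(u,v)\widehat\phi_j(u,v')/p^2$. This is a $(k+1,p^{2b})$-sum of size $p^d$. After rescaling, the error is
\[
 O\bigl(p^{2k+2}\cdot p^{2b(k+1)}\cdot p\bigr)=O(p^{d-1}).
\]

The second term is a sum over pairs $(u,v)$. Take $X_j$ to be the range of the first $b$ digits of $u_j$ for $1\le j\le k+1$, take $X_{k+2}$ to be the range of $v$, and put the remaining digits into $X_0$. Use the factors $\widehat\phi_j/p$ and the further factor $y/p^{b+k+1}$, which does not depend on $v$. This is a $(k+2,p^b)$-sum of size $p^d$. After rescaling, the error is
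\[
 O\bigl(p^{b+2k+2}\cdot p^{b(k+2)}\cdot p\bigr)=O(p^{d-1}),
\]
because $k+3\le2k+2$.

For large $N$ we therefore know $W$ to within $p^d/5$. If the estimate is below $p^d/4$, accept and output $\sum_{u\in[h]^d}y(u)\bmod p$.

\textbf{Correctness and time.} The guess $y=\Phi$ is accepted. The counting algorithm is deterministic, so the error bound holds for every guess. On any accepting branch we thus have $W<p^d/2$, and $y=\Phi$ at more than half of the points. Lemma~\ref{lem:zeros} then gives $y\equiv\Phi\pmod p$ everywhere, so the output is correct. The time is $\widetilde O(p^{d(1+c)}+p^{d+1})$. Both exponents are smaller than $d+b$, while $p^{d+b}=O(2^N)$.
\end{proof}

\subsection{Low-degree estimators}

Call a monomial \emph{transversal} if it is a product of $\ell$ variables, one from each edge class of $H_X$. The next lemma turns a bound on the values of an estimator into a bound on its coefficients. Its proof is in Section~\ref{sec:missing}.

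\begin{lemma}\label{lem:coeff}
Given a low-degree estimator with running time $O(m^{1+c})$, one can build in $O(M^{1+c})$ time a random circuit for a polynomial $\widetilde P$ with only transversal monomials. The coefficients $r_\mu$ of $R=\widetilde P-P$ satisfy
\[
 \E\sum_\mu r_\mu^2\le\nu,\qquad \nu=Q^{2g}M^{o(1)}.
\]
The construction depends only on $X$.
\end{lemma}

\begin{proof}[Proof of Theorem~\ref{thm:constant}(b)]
Apply Lemma~\ref{lem:maxsat} with $Q=2^{\lfloor aN\rfloor}$ and $g=k+1$. It suffices to decide whether some $\alpha\in X=\mathbb F_2^N$ has $\phi_j(\alpha)=1$ for all $j$. Call such a point a solution. The algorithm is as follows.
\begin{enumerate}
\item Build the circuit for $\widetilde P$. Independently, translate all the tables by one uniformly random element of $\mathbb F_2^N$.
\item Multiply the $0/1$ label of each edge of $H_X$ by an independent random sign. Call the result $x$.
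\item Compute $\partial_e\widetilde P(x)$ for all $e\in E_0$ by Lemma~\ref{lem:bs}. Flag $e$ if $x_e\ne0$ and $|\partial_e\widetilde P(x)|\ge1/2$.
\item For each flagged edge, test the $Q$ points of $X$ whose cycles contain it. Stop when a solution is found.
\end{enumerate}
The algorithm never reports a false solution.

For $e\in E_0$ put $\nu_e=\E\sum_{\mu\ni e}r_\mu^2$. A transversal monomial contains exactly one edge of $E_0$, so $\sum_e\nu_e\le\nu$. Distinct multilinear monomials are orthogonal under random signs. Hence, for every fixed translation,
\begin{equation}\label{eq:noise}
 \E\bigl(\partial_eR(x)\bigr)^2\le\nu_e .
\end{equation}

If $x_e\ne0$ and $e$ lies on the cycle of no solution, then $\partial_eP(x)=0$. By \eqref{eq:noise}, the expected number of such edges that are flagged is at most $4\nu$. The expected running time is therefore
\[
 O(M^{1+c}+\nu Q)=2^{(1-a)(1+c)N+o(N)}+2^{(2k+3)aN+o(N)}.
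\]
By \eqref{eq:a}, both exponents are below $(1-2\delta)N$ for some $\delta>0$ and large $N$.

Now suppose that a solution exists, and fix one. After the translation, the edge $e^*\in E_0$ of its cycle is uniform among the $M$ edges of $E_0$. As a function of the signs, $\partial_{e^*}P(x)$ is a nonzero multilinear polynomial of degree $\ell-1$ with integer coefficients. By Lemma~\ref{lem:zeros}, it has absolute value at least one with probability at least $2^{-\ell}$. By \eqref{eq:noise},
\[
 \Pr\bigl[|\partial_{e^*}R(x)|>1/2\bigr]\le\frac{4\nu}M=\frac{4\nu Q}{2^N}=o(1).
\]
So $e^*$ is flagged, and a solution is found, with probability at least $2^{-\ell}-o(1)$. Abort a run that exceeds a large constant times the expected time bound, and repeat a constant number of times.
\end{proof}

\section{Missing Proofs}\label{sec:missing}

\begin{proof}[Proof of Lemma~\ref{lem:lift}]
Delete from the Laplacian of $G(x)$ the row and column of one vertex of $U$. By Kirchhoff's theorem, the determinant of the resulting matrix is $\Tree(G(x))$. This matrix commutes with the exchange $v^+\leftrightarrow v^-$. It therefore splits into a block on the symmetric vectors and a block on the antisymmetric vectors.

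An edge $e$ inside $V$ enters the symmetric block through $(1+x_e)/2+(1-x_e)/2=1$. So that block does not depend on $x$. Call its determinant $\kappa$. Antisymmetric vectors vanish on $U$, and $e$ enters their block through $(1+x_e)/2-(1-x_e)/2=x_e$. So the antisymmetric block is $D-A(x)$.

The graph $G(\mathbf 1)$ is connected, so both of its blocks are positive definite. This gives $\kappa>0$. For every $x$ and every $y\ne0$, we also get
\[
 y^T(D-A(x))y\ge|y|^T(D-A(\mathbf 1))|y|>0,
\]
where $|y|$ is taken entrywise. Hence $\Tree(G(x))>0$, and $G(x)$ is connected.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:coeff}]
Run the estimator on $G(0)$. The graph $G(x)$ arises from $G(0)$ by multiplying each weight by $1+x_e$, $1-x_e$ or $1$. Substituting these factors gives a circuit $C(x)$ of size $O(M^{1+c})$. It satisfies $\E(C(x)-F(x))^2\le1$ whenever $\|x\|_\infty\le1/2$.

Let $\Delta=M^{o(1)}$ be an integer that is at least $\ell$, $\log_2(\ell M)$ and the degree bound of $C$. Let $F_\Delta$ be the series \eqref{eq:F} truncated after $j=\Delta$. Then $|F-F_\Delta|\le1$. So the random polynomial $Y=C-F_\Delta$ has degree at most $\Delta$, and $\E Y(x)^2\le4$ whenever $\|x\|_\infty\le1/2$.

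For a polynomial $f$, write $f^*$ for the sum of its transversal terms. Substitute $z_jx_e$ for $x_e$ when $e\in E_j$. Then $f^*$ is the coefficient of $z_0\cdots z_{\ell-1}$. Evaluating every gate modulo $z_0^2,\dots,z_{\ell-1}^2$ gives a circuit for $C^*$ that is larger by a factor $O(4^\ell)=O(1)$.

A closed walk with one edge in each class is odd and has length $\ell$. So \eqref{eq:F} and Lemma~\ref{lem:odd} give $F_\Delta^*=-2P/\Lambda$. Put $\widetilde P=-\Lambda C^*/2$. Then $R=-\Lambda Y^*/2$.

It remains to bound the coefficients of $Y^*$. Fix a sign vector $s$ and substitute $x_e=z_js_e$ for $e\in E_j$. Then $Y$ becomes a polynomial in $z$ with values in the $L^2$ space of the estimator's randomness. Its norm is at most $2$ on $[-1/2,1/2]^\ell$. Lemma~\ref{lem:bernstein} also holds for polynomials with values in $L^2$, as one sees by taking inner products with unit vectors. Applying it once in each variable gives
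\[
 \E\,Y^*(s)^2\le4(2\Delta)^{2\ell}.
\]
Average this over $s$. By orthogonality, the left side becomes the expected sum of the squared coefficients of $Y^*$. Therefore
\[
 \E\sum_\mu r_\mu^2\le\Lambda^2(2\Delta)^{2\ell}=Q^{2g}M^{o(1)}.\qedhere
\]
\end{proof}

\end{document}
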